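\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\BB}{\mathbb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\HC}{\BB H_{\BB C}}
\newcommand{\bz}{\bar\zeta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{\bf The Fishnet Wheel Integrals, Baxter's Equation and
Representations of the Conformal Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Libine interpreted the conformal box diagrams as intertwining operators on a
tensor product of two representations of the conformal group, and found their
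eigenvalues. We treat the basic diagrams with any number $J \ge 3$ of tensor
factors: the four-dimensional fishnet wheels with $J$ spokes and $n$ frames.
Here Schur's Lemma does not suffice.

From the quaternionic cross-ratio of a $2J$-gon we build operators that commute
with the addition of a frame. We prove that their eigenvalue on the ground state
satisfies a fourth order Baxter equation together with symmetry and analyticity
conditions, and that these conditions determine the anomalous dimension to all
orders. Quantization conditions for these diagrams had previously been taken
from the conjectural solution of planar ${\cal N}=4$ Yang-Mills theory; ours are
derived from the Feynman integrals. As a consequence, for all $J$ and $n$ the
renormalized value of the wheel is a single-valued multiple zeta value.
\end{abstract}

\section{Introduction}

A Feynman diagram encodes an integral, and for most diagrams nobody knows how to
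evaluate it. Frenkel and Libine \cite{FL} proposed to read these integrals as
intertwining operators for the conformal group, by means of quaternionic
analysis. Libine \cite{L1, L2} did so for the box diagrams. These define
operators on a tensor product of two spaces of harmonic functions. That product
is multiplicity free, so each operator is a sequence of scalars, and comparing
the scalars leads to the ``magic identities'' of \cite{DHSS}. He asked which other
diagrams can be understood in this way. The obstacle is that a product of three
or more factors has multiplicities.

We study the basic diagrams with $J \ge 3$ factors, in the Euclidean metric.
Let $\BB H$ be the quaternions and $N(Z)=|Z|^2$. Indices $i$ are taken modulo
$J$. For $Z,W \in \BB H^J$ put
$$
G(Z,W) = \prod_{i=1}^J \frac1{N(Z_i-W_i)}, \qquad
V(W) = \prod_{i=1}^J \frac1{N(W_i-W_{i+1})},
$$
and consider the conformally equivariant operator
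\begin{equation} \label{B-def}
(B\Phi)(Z) = \int_{\BB H^J} G(Z,W)\, V(W)\, \Phi(W) \,dW .
\end{equation}
Every integration over $\BB H$ uses Lebesgue measure divided by $\pi^2$.
The diagram of $B^n$ consists of $n$ concentric $J$-gons (the frames) crossed by
$J$ spokes. It is a square lattice on a cylinder, with $nJ$ integrated vertices
of valence four.

The integral $B^n1$ diverges. Put $\|Z\|^2=\sum_{i<j} N(Z_i-Z_j)$ and regularize
it as $w_n(\epsilon) = (B^n \|\cdot\|^{-\epsilon})(Z)$, where $\|Z\|=1$.
This has a pole of order $n$ at $\epsilon=0$. The {\em renormalized values}
$\gamma_{J,n}$ are defined by
\begin{equation} \label{gamma-def}
\gamma(g) = \sum_{n \ge 1} \gamma_{J,n}\, g^n
= - \operatorname*{Res}_{\epsilon=0}\, \log \sum_{n \ge 0} w_n(\epsilon)\, g^n,
\end{equation}
the residue being taken at each order in $g$. They do not depend on $Z$.
The series $\gamma(g)$ is the anomalous dimension of the operator $\tr \phi^J$
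in the planar fishnet field theory of G\"urdo\u{g}an and Kazakov \cite{GK}.

Broadhurst \cite{Bro} found $\gamma_{J,1} = -2\binom{2J-2}{J-1}\zeta(2J-3)$.
A formula for $n=2$ was obtained in \cite{ABBN, GK} from the conjectural Bethe
ansatz of ${\cal N}=4$ Yang-Mills theory. Gromov, Kazakov, Korchemsky, Negro and
Sizov \cite{GKKNS} related $B$ to a spin chain, whose integrability goes back to
Zamolodchikov \cite{Z}, and wrote down a fourth order Baxter equation for it.
Such an equation determines nothing until it is supplemented by quantization
conditions. These were extracted from the conjectural quantum spectral curve of
${\cal N}=4$ Yang-Mills theory, for $J=3$ in \cite{GKKNS} and in general in
\cite{GS, CGL}. The resulting series, such as
$$
\gamma(g) = -12\zeta(3)\,g + \bigl(189\zeta(7)-144\zeta(3)^2\bigr) g^2 + \dots
\qquad (J=3),
$$
consist of multiple zeta values as far as they have been computed; see also
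\cite{Gu}. Large Feynman diagrams are in general not expected to have this
property \cite{BS}. To our knowledge, in four dimensions neither the quantization
conditions nor this property had been derived from the integrals. For the
two-dimensional analogue see \cite{BEGR} and the references there.

Our main result (Theorem \ref{main-thm}) derives the Baxter equation and a set of
quantization conditions from (\ref{B-def}), for every $J$ and at finite
coupling. It also shows that they have exactly one solution in power series that
starts from the free theory. Solving them gives the following.

\begin{thm} \label{zeta-thm}
For all $J \ge 3$ and $n \ge 1$, the number $\gamma_{J,n}$ is a single-valued
multiple zeta value.
\end{thm}

The method is quaternionic. The closed polygon $Z_1, W_1, Z_2, W_2, \dots$ has a
cross-ratio $M \in \BB H^\times$, whose conjugacy class is conformally invariant.
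Inserting a character of $M$ into (\ref{B-def}) gives an operator that commutes
with $B$. This is a magic identity for any number of points. Baxter's equation
is the Euler characteristic of a Koszul complex. The quantization condition is
the antisymmetry of the numerator in Weyl's character formula.

Several ingredients have earlier sources. Commuting integral operators of this
kind were constructed for $SL(2,\BB C)$ in \cite{DKM}, and in four dimensions, with
spin, by Derkachov and Olivucci \cite{DO}. The Lax matrix is that of \cite{CDI}.
Letting it degenerate on an integral kernel is the method of Baxter and of
Pasquier and Gaudin \cite{PG}. Solving such equations order by order, by
cancellation of poles, follows the idea of Marboe and Volin \cite{MV}.

Section \ref{prelim} sets up the characters and the Lax matrices.
Section \ref{summary} recalls what we need about single-valued polylogarithms.
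Section \ref{integrals} treats the operator $B$, proves the magic identities and
states Theorem \ref{main-thm}. Section \ref{proof-section} contains its proof.

\section{Preliminaries} \label{prelim}

\subsection{Quaternions and the Characters of $\BB H^\times$}

We identify $\HC = \BB H \otimes \BB C$ with the complex $2\times2$ matrices, so
that $N=\det$. Throughout, $(a,b)$ is a pair of complex numbers with
$a-b \in \BB Z$, and $\zeta^a\bz^b = |\zeta|^{a+b}(\zeta/|\zeta|)^{a-b}$.
A function of $(a,b)$ is thus a sequence of functions of one complex variable,
indexed by $a-b$. The words ``holomorphic'' and ``pole'' refer to that variable.

For $M \in \BB H^\times$ with eigenvalues $\zeta,\bz$ put
$$
\chi_{a,b}(M) = \frac{\zeta^a\bz^b - \zeta^b\bz^a}{\zeta-\bz}.
$$
If $m=a-b-1 \ge 0$, this is $N(M)^b$ times the trace of $M$ on homogeneous
polynomials of degree $m$ on $\BB C^2$. The matrix coefficients of that
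representation are harmonic polynomials of degree $m$ in $M$ \cite{FL}. We have
$\chi_{1,0}=1$, $\chi_{b,a}=-\chi_{a,b}$ and
\begin{equation} \label{chi}
\chi_{-a,-b}(M) = -\frac{\chi_{a,b}(M^{-1})}{N(M)}, \qquad
|\chi_{a,b}(M)| \le |a-b| \cdot |M|^{\re(a+b)-1}.
\end{equation}

\begin{lem} \label{one-vertex}
Let $h$ be a homogeneous harmonic polynomial of degree $a-b-1 \ge 0$, and let
$|\re(a+b)|<1$. For $W \ne W'$ in $\BB H$, let $\pi(Z)$ be either
$(Z-W')^{-1}(Z-W)$ or $(Z-W)(Z-W')^{-1}$. Put
$f(Z) = N(Z-W')^{-1} N(\pi(Z))^b\, h(\pi(Z))$. Then
$$
\int_{\BB H} \frac{f(T)\,dT}{N(Z-T)\,N(T-W)\,N(T-W')}
= -\frac{f(Z)}{ab\, N(W-W')}.
$$
\end{lem}

\begin{proof}
The map $\pi$ has Jacobian $N(W-W')^2/N(T-W')^4$ at $T$, and
$$
N(\pi(Z)-\pi(T)) = \frac{N(Z-T)\,N(W-W')}{N(Z-W')\,N(T-W')}.
$$
Substituting $\pi(T)$ for $T$ therefore reduces the claim to
$$
\int_{\BB H} \frac{N(T)^{b-1}h(T)}{N(Z-T)}\,dT = -\frac{N(Z)^b h(Z)}{ab}.
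$$
This integral converges absolutely. Since $\square(N^bh) = 4ab\,N^{b-1}h$, the
two sides have the same Laplacian. Both are homogeneous of a degree with real
part in $(-2,0)$, so they are equal.
\end{proof}

\subsection{The Conformal Algebra and Its Lax Matrices}

Let $X = \binom{X'}{X''}$ be a $4\times2$ matrix made of two square blocks. To a
function $f(Z)$ we attach $N(X')^{-1} f(X''X'^{-1})$, which has weight $-1$ under
$GL(2)$ acting on the right. The operators
$$
E_{AB} = \sum_{\alpha=1}^2 X_{A\alpha} \frac{\partial}{\partial X_{B\alpha}},
\qquad 1 \le A,B \le 4,
$$
preserve the weight. So they act on functions and distributions on $\BB H$, as
differential operators with polynomial coefficients. Up to conventions, this is
the action $\pi^0_l$ of $\mathfrak{gl}(2,\HC) \simeq \mathfrak{gl}(4,\BB C)$ from
\cite{L1}, applied to all functions. It is induced from a character of a
parabolic subalgebra, so central elements of the enveloping algebra act by
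scalars. The function $f=1$ is a highest weight vector of weight $(-1,-1,0,0)$.

Let $E=(E_{AB})$ and $L(u)=u-E$. Define an operator-valued matrix on
$\Lambda^k\BB C^4$ by
\begin{equation} \label{fusion}
L^{(k)}(u)\,(v_1 \wedge \dots \wedge v_k) =
L(u)v_1 \wedge L(u+1)v_2 \wedge \dots \wedge L(u+k-1)v_k,
\end{equation}
with operators composed in the order written. The commutation relations of the
$E_{AB}$ show that the right side is antisymmetric in the $v_j$. The entries of
$L^{(k)}$ are the usual quantum minors \cite{Mo}. Writing $L_i$ for $L$ acting on
the variable $Z_i$, we put
$$
t_k(u) = \tr \bigl( L_1^{(k)}(u) \cdots L_J^{(k)}(u) \bigr), \qquad 0 \le k \le 4.
$$

\begin{lem} \label{transfer}
\begin{enumerate}
\item $t_4(u-1) = \bigl(u(u+1)^2(u+2)\bigr)^J$, and $t_3(u-1)$ is divisible by
$u^J(u+1)^J$.
\item The function $1$ is an eigenfunction of $t_k(u)$. Its eigenvalues are
\begin{align*}
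t_1^0(u-1) &= 2u^J+2(u-1)^J, \\
t_2^0(u-1) &= u^J\bigl((u+1)^J+4u^J+(u-1)^J\bigr), \\
t_3^0(u-1) &= u^J(u+1)^J\bigl(2u^J+2(u+1)^J\bigr).
\end{align*}
\item Let $\Phi$ be a distribution on $\BB H^J$ that is homogeneous of degree
$-\epsilon$ and invariant under simultaneous translations and rotations. Put
$c=\epsilon(J-2-\epsilon/2)$. Then for $k=1,2,3$
$$
\bigl(t_k(u)-t_k^0(u)\bigr)\Phi = -\binom2{k-1}\, c\, u^{kJ-2}\,\Phi
+ \text{lower powers of $u$}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
On a highest weight vector of weight $\lambda$, the matrix $L^{(k)}(u)$ is
triangular. Its diagonal entry for $A_1<\dots<A_k$ is
$\prod_j (u+j-1-\lambda_{A_j})$. This gives part 2. Since $L^{(4)}$ is central,
it also gives $L^{(4)}(u)=(u+1)(u+2)^2(u+3)$.

On functions of weight $w$ one computes $E^2=(2+w)E$, so here $E^2=E$. Hence
$L(u+3)(u+2+E)=(u+2)(u+3)$. By (\ref{fusion}), the matrix $\hat L$ of signed
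$3\times3$ minors satisfies $\hat L(u)L(u+3)=L^{(4)}(u)$. Therefore
$\hat L(u) = (u+1)(u+2)(u+2+E)$, which proves part 1.

For part 3, consider the three leading coefficients of $t_k(u)$. A term that
involves at most one variable $Z_i$ is central, hence a scalar. The other terms
occur only at $u^{kJ-2}$. Up to a scalar, their sum is
$$
\binom2{k-1} \sum_{i<j} \tr (E^{(i)}E^{(j)}) =
\frac12 \binom2{k-1} \tr \Bigl(\sum_i E^{(i)}\Bigr)^2 + \text{const}.
$$
For the diagonal action, $\Phi$ is a highest weight vector of weight
$\lambda=(\frac\epsilon2-J, \frac\epsilon2-J, -\frac\epsilon2, -\frac\epsilon2)$.
The Casimir operator acts on it by
$\sum\lambda_A^2+\sum_{A<B}(\lambda_A-\lambda_B) = 2J^2-4J-2c$.
Subtract the case $\Phi=1$, $\epsilon=0$.
\end{proof}

\section{Summary of Results on Single-Valued Polylogarithms} \label{summary}

Brown \cite{Br1} constructed single-valued functions ${\cal L}_w$ on
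$\BB C \setminus \{0,1\}$, indexed by words $w$ in the letters $0$ and $1$. They
are polynomials in multiple polylogarithms and their complex conjugates, with
${\cal L}_\emptyset=1$ and $\partial_\zeta {\cal L}_{wx} = {\cal L}_w/(\zeta-x)$.
For example, ${\cal L}_0=\log|\zeta|^2$. The $\BB Q$-span $\cZ$ of their
regularized values at $1$ is the algebra of {\em single-valued multiple zeta
values} \cite{Br2}. It is a subalgebra of the algebra of multiple zeta values. It
contains every $\zeta(2k+1)$, and conjecturally it does not contain $\pi^2$.

Let $\cS$ be the span of the ${\cal L}_w$ over
$\cZ[\zeta^{\pm1},\bz^{\pm1},(1-\zeta)^{-1},(1-\bz)^{-1}]$.

\begin{thm}[\cite{Br1, Br2}; Section 2 of \cite{S}] \label{sv}
The space $\cS$ is an algebra. It is stable under $\zeta \mapsto \bz$,
$\zeta \mapsto 1/\zeta$, $\zeta \mapsto 1-\zeta$ and $\partial_\zeta$, and
$\partial_\zeta: \cS \to \cS$ is onto. Near $0$, each $f \in \cS$ has a convergent
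expansion $\sum c_{klj}\,\zeta^k\bz^l \log^j|\zeta|^2$ with $c_{klj} \in \cZ$,
where $k,l$ are bounded below and $j$ is bounded.
\end{thm}

By symmetry there are similar expansions at $1$ and $\infty$.
Put $\theta=\zeta\partial_\zeta$ and $\bar\theta=\bz\partial_{\bz}$. Let $\cA$ be the
space of distributions on $\BB C^\times$ of the form
$\sum \theta^i\bar\theta^j f_{ij}$, where the sum is finite and the
$f_{ij} \in \cS$ are integrable near $1$. The Mellin transform of $f \in \cA$ is
$$
\hat f(a,b) = \frac1\pi \int_{\BB C^\times} f(\zeta)\, \zeta^{-a}\bz^{-b}\,
\frac{d^2\zeta}{|\zeta|^2}.
$$
Here we split $f$ by a smooth radial partition of unity, and define the parts
near $0$ and near $\infty$ by analytic continuation. Thus $\hat f$ is meromorphic,
and it vanishes for $f=\zeta^k\bz^l\log^j|\zeta|^2$. Also
$\widehat{\theta f}=a\hat f$ and $\widehat{\zeta f}(a,b)=\hat f(a-1,b)$.
We write $\cM = \{\hat f ;\: f \in \cA\}$.

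\section{Wheel Integrals and Magic Identities} \label{integrals}

\subsection{The Operator That Adds a Frame}

Let $\Sigma$ be the sphere $\{\|Z\|=1,\ \sum Z_i=0\}$. We identify a function on
$\Sigma$ with its translation invariant extension that is homogeneous of degree
$-\epsilon$. Then $B$ becomes an operator $B_\epsilon$ on functions on $\Sigma$.
Fix $0<\delta<1/J$.

\begin{prop} \label{B-prop}
For $0<\re\epsilon<2$, $B_\epsilon$ is a compact operator from bounded Borel
functions on $\Sigma$ to $C(\Sigma)$. Moreover,
$$
B_\epsilon\Phi = \epsilon^{-1}\ell(\Phi) \cdot 1 + B'_\epsilon\Phi,
$$
where $\ell$ is a positive functional, $\ell(1)>0$, and $B'_\epsilon$ is
holomorphic for $-\delta<\re\epsilon<2$.
\end{prop}

\begin{proof}
Let $\delta'$ be $0$ or $\delta$. We claim that for all $Z \in \BB H^J$, $R>0$ and
$j$,
\begin{equation} \label{shell}
\int_{R \le \|W\| \le 2R} \frac{G(Z,W)\,V(W)}{|Z_j-W_j|^{\delta'}}\,dW
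\le C R^{2J-4-\delta'} \int_{\BB H} \frac{dT}{\prod_i (R+|T-Z_i|)^2}.
\end{equation}
By scaling we may take $R=1$. Some side of the polygon $W$ then has length
bounded below. So $V$ is at most a constant times a sum of $J$ open chains, each
obtained by omitting one factor. Cover $\BB H$ by balls of a fixed radius and
bounded overlap, such that every $W$ in the domain has all its points in one ball.

Consider the ball with center $T$. If $Z_i$ is far from it, the corresponding
factor of $G$ is $O((1+|T-Z_i|)^{-2})$. What remains has a bounded integral.
Indeed, integrate along the chain one vertex at a time, using
$$
\int_{\text{ball}} \frac{dW}{|W-Z|^{2+\eta}\,|W-W'|^2} \le \frac{C}{|Z-W'|^{\eta}}
\qquad (0<\eta<2)
$$
for $Z,W'$ in a bounded set, and $x^{-s}y^{-t} \le x^{-s-t}+y^{-s-t}$. Even if every
exponent $2$ in $G$ is raised to $2+\delta$, the exponents that occur are at most
$2+J\delta<3$. Summing over the balls gives (\ref{shell}).

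By H\"older's inequality, the right side of (\ref{shell}) is always
$O(R^{-\delta'})$. If $Z \in \Sigma$, then for each $T$ one of the distances
$|T-Z_i|$ is bounded below. In that case the right side is
$O(R^{2}\log(2/R))$ for $R \le 1$ and $\delta'=0$. So the sum of the dyadic
pieces of $B_\epsilon$ converges in norm for $0<\re\epsilon<2$.

Next, $\bigl| |x|^{-2}-|y|^{-2} \bigr| \le C|x-y|^\delta(|x|^{-2-\delta}+|y|^{-2-\delta})$.
Changing one $Z_i$ at a time and using (\ref{shell}), we get
$$
\int_{R \le \|W\| \le 2R} |G(Z,W)-G(Z',W)|\,V(W)\,dW
\le C \bigl( |Z-Z'|/R \bigr)^\delta .
$$
By the Arzel\`a--Ascoli theorem, each dyadic piece is compact. Taking $Z'=0$, we
see that $B_\epsilon\Phi$ differs from
\begin{equation} \label{pole}
\int_{\|W\| \ge 1} G(0,W)\,V(W)\,\Phi(W)\,dW
\end{equation}
by an operator that is holomorphic for $-\delta<\re\epsilon<2$. By homogeneity,
(\ref{pole}) equals $\ell(\Phi)/\epsilon$ with $\ell$ independent of $\epsilon$.
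\end{proof}

For real $\epsilon \in (0,2)$ the kernel is positive. By the Krein--Rutman theorem,
the spectral radius $\lambda(\epsilon)$ of $B_\epsilon$ is a simple eigenvalue, and
it is the only eigenvalue with a positive eigenfunction. We call this
eigenfunction $\Phi$ the {\em ground state}, and we call $g=1/\lambda(\epsilon)$ the
{\em coupling}. By uniqueness, $\Phi$ is invariant under rotations and under the
dihedral group acting on the indices.

For small $g$ this can be made explicit. Put $\Phi=(1-gB'_\epsilon)^{-1}1$. Then
\begin{equation} \label{resolvent}
(1-gB_\epsilon)\Phi = 1-g\,\ell(\Phi)/\epsilon .
\end{equation}
The equation $\epsilon=g\,\ell(\Phi)$ has a holomorphic solution
$\epsilon(g)=\ell(1)g+O(g^2)$. For small $g>0$ the corresponding $\Phi$ is positive,
so it is the ground state. It is holomorphic in $g$ near $0$, and it equals $1$ at
$g=0$. By (\ref{resolvent}),
$$
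\sum_n w_n(\epsilon)g^n = (1-gB_\epsilon)^{-1}1
= \frac{\epsilon\,\Phi}{\epsilon-g\,\ell(\Phi)} .
$$
This is $(1-\epsilon(g)/\epsilon)^{-1}$ times a holomorphic function of
$(g,\epsilon)$ that equals $1$ at the origin. So (\ref{gamma-def}) gives
\begin{equation} \label{gamma-eps}
\gamma(g) = -\epsilon(g).
\end{equation}

\subsection{Magic Identities}

For $Z,W \in \BB H^J$ define
$$
\pi_i = (Z_i-W_i)^{-1}(Z_i-W_{i-1}), \qquad M = \pi_J \cdots \pi_1, \qquad
K_{a,b}(Z,W) = \chi_{a,b}(M)\,G(Z,W).
$$
We call $M$ the {\em cross-ratio} of $(Z,W)$. It is conjugate to
$\pi'_J\cdots\pi'_1$, where $\pi'_i=(Z_{i+1}-W_i)(Z_i-W_i)^{-1}$. Put
$$
(\cQ_{a,b}\Phi)(Z) = \int_{\BB H^J} K_{a,b}(Z,W)\,V(W)\,\Phi(W)\,dW .
$$
Thus $\cQ_{1,0}=B$ and $\cQ_{b,a}=-\cQ_{a,b}$. With $\alpha=(\re(a+b)+1)/2$, the
bound (\ref{chi}) gives
\begin{equation} \label{K-bound}
|K_{a,b}(Z,W)| \le |a-b| \prod_i N(Z_i-W_i)^{-\alpha}\, N(Z_i-W_{i-1})^{\alpha-1}.
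\end{equation}
For $0\le\alpha\le1$ the product is at most the sum of $G$ and a cyclic shift of $G$.
So $\cQ_{a,b}$ is bounded in that range.

\begin{thm} \label{magic}
If $|\re(a+b)|<1$ and $0<\re\epsilon<2$, then $\cQ_{a,b}B = B\cQ_{a,b}$.
\end{thm}

\begin{proof}
We may assume $a-b \ge 1$. Put
$$
\tilde K(Z,W) = K_{a,b}(Z,W) \prod_i \frac1{N(Z_i-W_i)\,N(Z_i-W_{i-1})}.
$$
As a function of $Z_i$, the kernel $K_{a,b}$ has the form in Lemma \ref{one-vertex},
with $\pi=\pi_i$. As a function of $W_i$ it has that form with $\pi=\pi'_i$.
Applying the lemma $J$ times in each case, we find
\begin{align*}
K_{a,b}(Z,W)\,V(W) &= (-ab)^J \int G(Z,T)\,\tilde K(T,W)\,dT, \\
V(Z)\,K_{a,b}(Z,W) &= (-ab)^J \int \tilde K(Z,T)\,G(T,W)\,dT.
\end{align*}
In operator notation, $(KV)GV = (-ab)^J G\tilde K GV = G(VK)V$, which is the claim.
For $a-b=1$ and real $a$ all these kernels are positive and all these integrals
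are finite. By (\ref{K-bound}), this justifies Fubini's theorem in general.
\end{proof}

\subsection{Statement of the Main Result}

Call a function of $(a,b)$ {\em admissible of width $\rho$} if it is holomorphic
for $|\re(a+b)|<\rho$ and bounded by a polynomial in $|a|+|b|$ on each closed
substrip. Write
$$
D_aF = F(a+1,b)-2F(a,b)+F(a-1,b),
$$
and similarly $D_bF$. Given $g$, consider the following conditions on a function
$Q(a,b)$ and three polynomials $p,q,r$.

\begin{enumerate}
\item[(Q1)] $Q$ is admissible of width $3$, and $Q(a,b)=-Q(b,a)=-Q(-a,-b)$.
\item[(Q2)] The degrees of $p,q,r$ are at most $J-2$, $J-3$, $2J-3$ respectively.
For $|\re(a+b)|<1$, {\em Baxter's equation} holds:
\begin{equation} \label{baxter}
D_a\bigl(a^J D_aQ\bigr) + p(a)\,D_aQ
+ q(a)\bigl(Q(a+1,b)-Q(a-1,b)\bigr) + \frac{r(a)}{a^J}\,Q = 0.
\end{equation}
\item[(Q3)] $Q(1,0)=1$ and $\lim_{a \uparrow 2} (2-a)^J Q(a,a-1) = g$.
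\end{enumerate}

A {\em formal solution} consists of power series $Q=\sum Q_kg^k$, $p=\sum p_kg^k$,
$q=\sum q_kg^k$, $r=\sum r_kg^k$ that satisfy (Q1)--(Q3) at each order in $g$,
with $Q_0=a-b$ and $p_0=q_0=r_0=0$.

\begin{thm} \label{main-thm}
Let $J \ge 3$.
\begin{enumerate}
\item Let $0<\epsilon<2$, with ground state $\Phi$ and coupling $g$. Then
$g\,\cQ_{a,b}\Phi = Q(a,b)\,\Phi$ for a scalar function $Q$. There are polynomials
$p,q,r$ such that (Q1)--(Q3) hold and
\begin{equation} \label{top}
p(a) = \epsilon\,(J-2-\epsilon/2)\,a^{J-2} + \text{lower powers of $a$}.
\end{equation}
\item There is exactly one formal solution. It converges for small $g$, and for
small $g>0$ its sum is the solution in part 1.
\item In the formal solution, every $Q_k$ lies in $\cM$, and every $p_k$, $q_k$,
$r_k$ has its coefficients in $\cZ$.
\end{enumerate}
\end{thm}

Theorem \ref{zeta-thm} follows. By (\ref{top}) and part 3, the series
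$\epsilon(J-2-\epsilon/2)$ lies in $g\cZ[[g]]$. Since $J \ne 2$, so does
$\epsilon(g)$, and we conclude by (\ref{gamma-eps}). A simple eigenvalue depends
analytically on parameters, so the formal solution also determines
$\lambda(\epsilon)$ on the whole interval $(0,2)$.

\begin{rem}
Multiplied by $a^J$, equation (\ref{baxter}) is the Mellin transform of an
ordinary differential equation of order $2J$ with singular points $0,1,\infty$.
Condition (Q1) says that this equation has a single-valued solution that is odd
under $\zeta \mapsto \bz$. This resembles the analytic Langlands correspondence
\cite{EFK}, with $\cQ_{a,b}$ in the role of the Hecke operators.

Conditions (Q1) and (Q3) take the place of the quantization conditions of
\cite{GKKNS, GS, CGL}, which are phrased in terms of asymptotic solutions. We do not
prove that the two formulations are equivalent. Nor do we claim that every
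solution of (Q1)--(Q3) at finite $g$ comes from an eigenfunction of $B$.
\end{rem}

\subsection{Example: The First Order}

This subsection is not used in the proofs. The first step of the recursion in
Subsection \ref{recursion} gives
$$
D_aD_bQ_1 = \frac{a-b}{(-ab)^J}.
$$
The right side is the Mellin transform of $(\zeta-\bz)\,l^{(J-1)}(\zeta)$. Here
$l^{(J-1)}$ is the $(J-1)$-loop ladder integral, with three of its points at
$0,1,\infty$ and the fourth at a quaternion with eigenvalues $\zeta,\bz$. So $Q$ is
a deformation, to all orders in $g$, of the ladder integral that
underlies \cite{L1}. For $J=3$ one finds
$$
p_1=12\zeta(3)\,a, \qquad q_1=6\zeta(3), \qquad r_1=-1.
$$
By (\ref{top}) this gives $\gamma_{3,1}=-12\zeta(3)$, which is Broadhurst's value.

\section{Proof of Theorem \ref{main-thm}} \label{proof-section}

\subsection{Preliminary Lemmas}

The first lemma is Baxter's equation for the kernels.

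\begin{lem} \label{kernel-lem}
Fix distinct points $W_1,\dots,W_J$, and let $|\re(a+b)|<1$ with $a \ne 0$. As
distributions in $Z$,
\begin{multline} \label{kernel-baxter}
(a-1)^J K_{a-2,b} - t_1(a-1)K_{a-1,b} + \frac{t_2(a-1)}{a^J}K_{a,b} \\
- \frac{t_3(a-1)}{a^J(a+1)^J}K_{a+1,b} + (a+1)^J K_{a+2,b} = 0.
\end{multline}
\end{lem}

\begin{proof}
{\em One variable.}
Let $\eta_i$ be the $2\times4$ matrix $(-W_i,\,1)$, and let
$\cW_i=\ker\eta_i=\{\binom{v}{W_iv}\} \subset \BB C^4$. Let $X$ be the $4\times2$
matrix that represents $Z_i$. In the coordinate $v$, the projection
$\cW_{i-1} \to \cW_i$ along the column space of $X$ is $\pi_i$. For a polynomial $f$
on $\cW_i$, homogeneous of degree $m=a-b-1 \ge 0$, put
$$
(R_{i,a}f)(w) = c_i(X)\, f(\pi_iw), \qquad w \in \cW_{i-1}, \qquad
c_i(X) = \frac{\det(\eta_{i-1}X)^b}{\det(\eta_iX)^{b+1}} .
$$
So $R_{i,a}$ is a matrix of functions of $Z_i$, of weight $-1$. By the definition
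of $K_{a,b}$,
$$
\tr (R_{1,a} \cdots R_{J,a}) = K_{a,b}.
$$

Fix $w$ and consider the $\BB C^4$-valued function
$\omega = c_i(X)\, f(\pi_iw)\,\pi_iw$ of $X$. We claim that
\begin{equation} \label{key}
L(a+1)\,\omega = (a+1)\, c_i(X)\, f(\pi_iw)\, w .
\end{equation}
We have $E\omega = X \operatorname{div}\omega$, where
$(\operatorname{div}\omega)_\alpha = \sum_B \partial\omega_B/\partial X_{B\alpha}$.
Write $\pi_iw = w-X\tau$, with $\tau=(\eta_iX)^{-1}\eta_iw$. Since $\omega$ takes values in
$\cW_i$, the divergence involves only derivatives along $\cW_i$. These do not
change $\eta_iX$ or $\tau$.

Moving the column $\alpha$ of $X$ in a direction $y \in \cW_i$ changes $\pi_iw$ by
$-\tau_\alpha y$. The vector field $f(y)\,y$ on the plane $\cW_i$ has divergence
$(m+2)f$. Finally, the derivative of $\log\det(\eta_{i-1}X)$ in the direction
$y=\pi_iw$ is $-\tau_\alpha$, because $\eta_{i-1}\pi_iw=-\eta_{i-1}X\tau$. Hence
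$$
\operatorname{div}\omega = -(m+2+b)\,c_i f\,\tau, \qquad
E\omega = (a+1)\,c_if \cdot (\pi_iw-w),
$$
which is (\ref{key}).

{\em The Koszul complex.}
Let $C_i^k$ be the space of $\Lambda^k\BB C^4$-valued polynomials on $\cW_i$ that
are homogeneous of degree $m+k$. Define $d:C_i^k \to C_i^{k+1}$ by
$(d\xi)(w)=\xi(w) \wedge w$. This complex is a direct sum of homogeneous pieces of
the Koszul complex of the plane $\cW_i$. The only cohomology of the latter is
$\Lambda^2\cW_i$, in polynomial degree $0$. That term does not occur when $m \ge 0$,
so $C_i^\bullet$ is exact.

For generic $a$ define maps $C_i^k \to C_{i-1}^k$, depending on $Z_i$, by
$$
\frac{L_i^{(k)}(a+1)\, R_{i,a+k}}{(a+1)(a+2)\cdots(a+k)} .
$$
By (\ref{fusion}), and by (\ref{key}) with $a+k$ in place of $a$, they commute with
$d$. Their product over $i=1,\dots,J$ is an endomorphism of the finite-dimensional
exact complex $C_J^\bullet=C_0^\bullet$. So the alternating sum of its traces
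vanishes:
$$
\sum_{k=0}^4 (-1)^k\, \frac{t_k(a+1)\,K_{a+k,b}}{\bigl((a+1)\cdots(a+k)\bigr)^J} = 0.
$$
Replace $a$ by $a-2$ and use Lemma \ref{transfer}. This gives
(\ref{kernel-baxter}) for $a-b \ge 3$, at all points where no $Z_i$ equals $W_i$ or
$W_{i-1}$.

{\em All values of $a-b$.}
At a point with $\zeta \ne \bz$, the left side of (\ref{kernel-baxter}) times $a^J$
has the form $\zeta^a\bz^b A + \zeta^b\bz^a A'$, where $A$ and $A'$ are polynomials in
$(a,b)$. Fix $a+b$ and let $a-b$ run over all large integers. The two exponentials
are distinct, so $A=A'=0$. By continuity, the identity holds for every $a-b$ away
from the singular set.

{\em Distributions.}
Each of the five kernels is a finite sum of products, over $i$, of elements of
$$
N(\pi_i)^b \cdot \BB C\bigl[Z_i,\ N(Z_i-W_i)^{-1},\ N(Z_i-W_{i-1})^{-1}\bigr].
$$
If $2b \notin \BB Z$, the singular terms of such a function have non-integer degrees
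of homogeneity. The function then has a canonical extension to a distribution,
namely Hadamard's finite part. This extension is linear, commutes with
differential operators that have polynomial coefficients, and agrees with the
usual one on locally integrable functions. By (\ref{K-bound}), the five kernels are
locally integrable when $|\re(a+b)|<1$. This proves the lemma for
$2b \notin \BB Z$, and the rest follows by continuity.
\end{proof}

The second lemma collects the properties of $\cM$.

\begin{lem} \label{mellin}
\begin{enumerate}
\item $\cM$ is a module over $\cZ[a^{\pm1},b^{\pm1}]$ that contains $1$. It is stable
under integer shifts of $a$ and $b$, and under $(a,b) \mapsto (b,a)$ and
$(a,b) \mapsto (-a,-b)$.
\item If $F \in \cM$ and $a_0,b_0 \in \BB Z$, then all Laurent coefficients of
$F(a_0+s,b_0+s)$ at $s=0$ lie in $\cZ$. In particular,
$\cM \cap \BB C[a,b] = \cZ[a,b]$.
\item Let $F$ be admissible of width $2$ and $D=D_a$, or let $F$ be admissible of
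width $3$ and $D=D_aD_b$. If $DF \in \cM$, then $F \in \cM+\BB C[a,b]$. If $DF=0$, then
$F$ is a polynomial.
\end{enumerate}
\end{lem}

\begin{proof}
1. We have $\theta\,(\bz-1)^{-1}=\pi\delta_1$, whose transform is $1$. The stability
statements follow from Theorem \ref{sv}. It remains to divide by $a$.

Let $f \in \cS$ be integrable near $1$, and choose $h \in \cS$ with $\theta h=f$ away
from $1$. Grade the expansions at $1$ by total degree in $\zeta-1$ and $\bz-1$.
Since $f$ has no terms of degree $\le -2$, the part of $h$ of negative degree is
killed by $\partial_\zeta$. So this part lies in $\cZ[(\bz-1)^{-1}]$, and we may subtract
it. Then $h$ grows at most logarithmically at $1$, and $\theta h=f$ as distributions.
Hence $\hat f/a=\hat h \in \cM$.

2. After a shift we may take $a_0=b_0=0$. The polar part of $\hat f(s,s)$ comes from
the terms $\log^j|\zeta|^2$ in the expansions of $f$ at $0$ and $\infty$. Each such term
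contributes $\pm j!\,s^{-j-1}$ times its coefficient. So the polar coefficients lie in
$\cZ$. The coefficient of $s^j$, for $j \ge 0$, is a polar coefficient of
$F/a^{j+1} \in \cM$.

3. We first note that every $f \in \cS$ agrees away from $1$ with an element of
$\cA$. Indeed, subtracting finitely many terms $(\zeta-1)^k(\bz-1)^l\log^j|\zeta-1|^2$
with $k+l \le -2$ makes $f$ integrable near $1$. Each of them is $\partial_\zeta$ or
$\partial_{\bz}$ of a rational combination of similar terms of degree $k+l+1$, and we
can iterate.

By the Paley--Wiener--Schwartz theorem, $F$ is the Mellin transform of a
distribution $\beta$ such that $|\zeta|^t\beta$ is tempered on the cylinder
$\BB C^\times \simeq \BB R \times S^1$ for all $|t|$ less than the width. So for
$|\re(a+b)|<1$, the function $DF$ is the transform of $\mu\beta$, where
$\mu=(1-\zeta)^2/\zeta$ or $\mu=|1-\zeta|^4/|\zeta|^2$.

Suppose $DF=\hat\psi$ with $\psi \in \cA$. We may subtract from $\psi$ any
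$\cZ$-combination of the functions $\zeta^k\bz^l\log^j|\zeta|^2$ without changing
$\hat\psi$. So we may assume that the expansion of $\psi$ at $0$ has only terms with
$k+l>0$, and the expansion at $\infty$ only terms with $k+l \le 0$. A term with $k+l=0$
would give $\hat\psi$ a pole on $\re(a+b)=0$, so there is none. Now the integral for
$\hat\psi$ converges on that line. By Fourier uniqueness, $\mu\beta=\psi$.

Thus $\beta$ agrees with $\psi/\mu \in \cS$ away from $1$. So $\beta$ is the sum of an
element of $\cA$ and a distribution supported at $1$. The transform of the latter
is a polynomial. If $DF=0$, then $\beta$ itself is supported at $1$.
\end{proof}

\subsection{The Ground State Satisfies the Equations}

We prove part 1 of Theorem \ref{main-thm}. The eigenvalue $1/g$ is simple, so
Theorem \ref{magic} gives $g\,\cQ_{a,b}\Phi=Q(a,b)\Phi$ almost everywhere, for
$|\re(a+b)|<1$. In particular $Q(1,0)=1$, by the continuation below.

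{\em Condition (Q1).}
For a test function $\phi$ on $\BB H^J$ put
$\kappa_{a,b}(W) = \int \phi(Z)\,K_{a,b}(Z,W)\,dZ$. For $-1<\alpha<2$ and $Z$ ranging
over a fixed ball,
$$
\int \frac{N(Z-W')^{\alpha-1}}{N(Z-W)^\alpha}\,dZ \le
\frac{C}{(2-\alpha)(1+\alpha)} \cdot \frac{(1+|W'|)^{2\alpha-2}}{(1+|W|)^{2\alpha}} .
$$
For $0\le\alpha\le1$ this follows from H\"older's inequality, and otherwise only one
factor is singular. Multiply these bounds around the polygon and use
(\ref{K-bound}):
\begin{equation} \label{smeared}
|\kappa_{a,b}(W)| \le \frac{C\,|a-b|}{(2-\alpha)^J(1+\alpha)^J}
\prod_i \frac1{(1+|W_i|)^2} .
\end{equation}
The last product is $O(G(Z,W))$ for any fixed $Z \in \Sigma$. By
Proposition \ref{B-prop}, the function
$\langle \phi,\cQ_{a,b}\Phi \rangle = \int \kappa_{a,b}V\Phi\,dW$ is therefore
admissible of width $3$. So $Q$ extends to an admissible function of width $3$, and
\begin{equation} \label{eigen}
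g\,\langle \phi,\cQ_{a,b}\Phi \rangle = Q(a,b)\,\langle \phi,\Phi \rangle
\end{equation}
holds in the whole strip, for every $\phi$.

Clearly $Q(b,a)=-Q(a,b)$. The relabeling $Z_i \mapsto Z_{-i}$, $W_i \mapsto W_{-i-1}$
replaces $M$ by a conjugate of $M^{-1}$, and $G$ by $G/N(M)$. By (\ref{chi}) it turns
$K_{a,b}$ into $-K_{-a,-b}$. It preserves $V$ and $\Phi$, so $Q(-a,-b)=-Q(a,b)$.

From now on fix $\phi=\prod_i\phi_i(Z_i) \ge 0$ of integral $1$, where the $\phi_i$
have disjoint supports.

{\em Condition (Q2).}
Pair (\ref{kernel-baxter}) with $\phi$, and integrate against $V\Phi\,dW$. This is
allowed by (\ref{smeared}). Move each $t_k$ onto $\phi$ and apply (\ref{eigen}) to the
resulting test function. We obtain (\ref{kernel-baxter}) with $Q$ in place of $K$,
and with each operator $t_k(u)$ replaced by the polynomial
\begin{equation} \label{tau}
\tau_k(u) = \langle \phi,t_k(u)\Phi \rangle / \langle \phi,\Phi \rangle .
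\end{equation}
If $\tau_k$ were $t_k^0$, this equation would be $D_a(a^JD_aQ)=0$. In general it is
(\ref{baxter}), where
\begin{gather*}
p-q = -(\tau_1-t_1^0)(a-1), \qquad
p+q = -\frac{(\tau_3-t_3^0)(a-1)}{a^J(a+1)^J}, \\
r = (\tau_2-t_2^0)(a-1) + 2a^Jp .
\end{gather*}
By Lemma \ref{transfer}, both $p-q$ and $p+q$ are polynomials of the form
$c\,a^{J-2}+\cdots$, and $(\tau_2-t_2^0)(a-1)=-2c\,a^{2J-2}+\cdots$. This proves
(\ref{top}) and the degree bounds.

{\em Condition (Q3).}
We have $K_{a,a-1}=\prod_i N(Z_i-W_i)^{-a}N(Z_i-W_{i-1})^{a-1}$. As $a \uparrow 2$, the
functional $f \mapsto (2-a)\int N(Z-W)^{-a}f(Z)\,dZ$ tends to $f(W)$. Hence
$(2-a)^J\kappa_{a,a-1}(W) \to \phi(W)/V(W)$ for almost all $W$. By (\ref{smeared}) and
dominated convergence,
$(2-a)^J\langle \phi,\cQ_{a,a-1}\Phi \rangle \to \langle \phi,\Phi \rangle$.
Together with (\ref{eigen}), this gives (Q3) and completes part 1.

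{\em Dependence on $g$.}
We show that the solution just found gives a formal solution. The ground state
is holomorphic in $g$ near $0$ and equals $1$ at $g=0$. By (\ref{tau}), the
polynomials $p,q,r$ are holomorphic in $g$ and vanish at $g=0$.

If all $|W_i|$ are large and $Z \in \operatorname{supp}\phi$, then
$\pi'_i=1+O(|W_i|^{-1})$. So, on each closed substrip,
$$
|\kappa_{a,b}(W)-(a-b)\,G(0,W)| \le C(1+|a|+|b|)^2\, G(0,W) \sum_j |W_j|^{-\delta}.
$$
If some $|W_i|$ is bounded, the same estimate follows from (\ref{smeared}). By
(\ref{shell}) and (\ref{pole}),
$$
\langle \phi,\cQ_{a,b}\Phi \rangle = (a-b)\,\ell(\Phi)/\epsilon
+ \text{a function holomorphic at $g=0$},
$$
with polynomial bounds in $(a,b)$ that are uniform for small complex $g$. Since
$g\,\ell(\Phi)/\epsilon=1$, equation (\ref{eigen}) shows that $Q$ is holomorphic in $g$,
that $Q_0=a-b$, and that each $Q_k$ is admissible of width $3$.

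The identities in (Q1)--(Q3) extend to complex $g$ by analytic continuation. For
the limit in (Q3), note that (\ref{baxter}) makes $(2-a)^JQ(a,a-1)$ jointly
holomorphic in $(a,g)$ near $(2,0)$. So the Taylor series in $g$ is a formal solution.

\subsection{Solving the Equations Order by Order} \label{recursion}

Let $Q,p,q,r$ be any formal solution. All statements below are meant at each
order in $g$.

Equation (\ref{baxter}) expresses $(a+1)^JQ(a+2,b)$ through the four values
$Q(a+j,b)$, $-2 \le j \le 1$, with the single denominator $a^J$. Together with the
symmetry $Q(-a,-b)=-Q(a,b)$, this continues $Q$ meromorphically to all $(a,b)$.
In the strip $|\re(a+b)|<4$, the only possible poles are $\pm(2,1)$ and $\pm(1,2)$,
and their order is at most $J$. Away from them $Q$ is polynomially bounded on
closed substrips. Put
$$
H = b^J D_bQ, \qquad P = a^J D_aH = (ab)^J D_aD_bQ .
$$
In the strip $|\re(a+b)|<2$, the function $D_aD_bQ$ can have poles only at
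$\pm(1,0)$ and $\pm(0,1)$, and the factor $(ab)^J$ cancels them. So $P$ is admissible
of width $2$. It is antisymmetric, and $H_0=P_0=0$. At $(1,0)$ only the term
$Q(a+1,b+1)$ contributes to $P$, so (Q3) gives
\begin{equation} \label{P-norm}
P(1,0)=(-1)^Jg .
\end{equation}
Applying $b^JD_b$ to (\ref{baxter}), we get
\begin{equation} \label{P-eq}
D_aP + \frac{p(a)}{a^J}\,P + q(a)\bigl(H(a+1,b)-H(a-1,b)\bigr)
+ \frac{r(a)}{a^J}\,H = 0.
\end{equation}
In particular $D_aP_1=0$. By Lemma \ref{mellin}, $P_1$ is a polynomial. Being
antisymmetric, it is a multiple of $a-b$, and so $P_1=(-1)^J(a-b)$.

We prove the following by induction on $k \ge 0$:
\begin{center}
$Q_j \in \cM$ and $q_j,r_j \in \cZ[a]$ for $j \le k$, \quad and \quad
$p_j \in \cZ[a]$ for $j<k$.
\end{center}
This holds for $k=0$. Assume it for $k$. Then $H_j,P_j \in \cM$ for $j \le k$.

{\em Step 1: the polynomial $p_k$.}
Since $H_0=P_0=0$, the coefficient of $g^{k+1}$ in (\ref{P-eq}) has the form
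\begin{equation} \label{step1}
D_aP_{k+1} + (-1)^J\,\frac{p_k(a)}{a^J}\,(a-b) = F, \qquad F \in \cM,
\end{equation}
where $F$ depends only on the data in the induction hypothesis. Restrict to the
line $b=a-1$. There
$$
D_aP_{k+1} = P_{k+1}(a+1,a-1) - 2P_{k+1}(a,a-1) + P_{k+1}(a-1,a-1).
$$
The last term vanishes identically, by antisymmetry. The other two are regular at
$a=0$, because $P$ is admissible of width $2$. As $\deg p_k<J$, it follows that
$(-1)^Jp_k(a)/a^J$ is the polar part of $F(a,a-1)$ at $a=0$. By part 2 of
Lemma \ref{mellin}, $p_k \in \cZ[a]$.

{\em Step 2: the function $P_{k+1}$.}
Now (\ref{step1}) gives $D_aP_{k+1} \in \cM$. By part 3 of Lemma \ref{mellin},
$P_{k+1} \in \cM+\rho$ for a complex polynomial $\rho$, which we may take to be
antisymmetric. Then $D_a\rho \in \cM \cap \BB C[a,b]=\cZ[a,b]$. So the coefficient of
$a^ib^j$ in $\rho$ lies in $\cZ$ whenever $i \ge 2$, and by antisymmetry also whenever
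$j \ge 2$. What is left of $\rho$ is a multiple of $a-b$. Evaluating at $(1,0)$, and
using (\ref{P-norm}) and part 2 of Lemma \ref{mellin}, we see that this multiple lies
in $\cZ$. Hence $P_{k+1} \in \cM$.

{\em Step 3: the function $Q_{k+1}$ and the polynomials $q_{k+1}$, $r_{k+1}$.}
We have $D_aD_bQ_{k+1}=P_{k+1}/(ab)^J \in \cM$. So $Q_{k+1} \in \cM+\rho$ for a new
complex polynomial $\rho$. By (Q1), we may take $\rho$ to be antisymmetric and odd
under $(a,b) \mapsto (-a,-b)$.

Take the coefficient of $g^{k+1}$ in (\ref{baxter}) and multiply it by $a^J$. The
polynomial $p_{k+1}$ does not occur, since $D_aQ_0=0$. We obtain
\begin{equation} \label{step3}
a^J D_a\bigl(a^JD_a\rho\bigr) + 2a^Jq_{k+1}(a) + (a-b)\,r_{k+1}(a)
\ \in\ \cM \cap \BB C[a,b] = \cZ[a,b].
\end{equation}
Reduce all coefficients modulo $\cZ$, so that they lie in the $\BB Q$-vector space
$\BB C/\cZ$. Write $D_a\rho=\sum_j \rho_j(a)\,b^j$. If $\rho_j \ne 0$ has degree $e$, then
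$a^JD_a(a^J\rho_j)$ has degree exactly $2J-2+e$.

By (Q2), the other two terms of (\ref{step3}) contribute a polynomial of degree at
most $2J-3$ to the coefficient of $b^1$, and nothing to higher powers of $b$. So
$\rho_j=0$ for $j \ge 1$. To the coefficient of $b^0$ they contribute a polynomial of
degree at most $2J-2$, so $\rho_0$ is constant. But $\rho_0$ is odd, so $\rho_0=0$.
Now (\ref{step3}) gives first $r_{k+1}=0$ and then $q_{k+1}=0$, modulo $\cZ$.

As in Step 2, $\rho$ is a multiple of $a-b$ modulo $\cZ[a,b]$. Since $Q_{k+1}(1,0)=0$,
this multiple lies in $\cZ$. Hence $Q_{k+1} \in \cM$, and the induction is complete.
This proves part 3 of Theorem \ref{main-thm}.

{\em Uniqueness.}
Suppose that two formal solutions have the same $Q_j,q_j,r_j$ for $j \le k$, and the
same $p_j$ for $j<k$. Then they have the same $F$ in (\ref{step1}), and so the same
$p_k$, by Step 1. The difference of the two functions $P_{k+1}$ is killed by $D_a$.
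By Lemma \ref{mellin} it is a polynomial, hence a multiple of $a-b$, and by
(\ref{P-norm}) it is zero.

The difference of the two functions $Q_{k+1}$ is then killed by $D_aD_b$, so it is
an odd antisymmetric polynomial $\rho$. With the differences of the $q_{k+1}$ and of
the $r_{k+1}$ inserted, the left side of (\ref{step3}) is now exactly zero. The degree
count of Step 3, carried out over $\BB C$, shows that all three differences vanish.
So the formal solution is unique, and it is the convergent one found in the previous
subsection. This proves part 2, and with it Theorems \ref{main-thm} and
\ref{zeta-thm}. \qed

\end{document}
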